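# Undecidability of Dynamical Degrees: Degree growth of rational surface maps

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

Three forms of the same degree, without common factor, define a rational map

$$f=[f_0:f_1:f_2]:{\bf P}^2\dashrightarrow{\bf P}^2.\tag{0.1}$$

All such maps will be assumed dominant. Common factors may cancel under iteration, and the basic invariant of $f$ is its dynamical degree

$$\delta(f):=\lim_{n\to\infty}(\deg f^n)^{1/n}.$$

Bedford and Kim [BK] determined $\delta$ for the two-step linear fractional recurrences by following the orbits of the exceptional curves and constructing a *stable model*. By this we mean a normal, ${\bf Q}$-factorial projective surface, birational to ${\bf P}^2$, on which $(f^n)^*=(f^*)^n$ for all $n$. Given a stable model, $\delta(f)$ is an eigenvalue of a rational matrix.

It is natural to ask for a procedure which determines the degree growth of an arbitrary map (0.1), or which at least recognizes the maps to which this method applies. We show that there is none.

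**Theorem 1.** *There is an algorithm which turns a counter machine ${\cal M}$ into two rational maps $f,g$ of ${\bf P}^2$, defined over ${\bf Q}$, with the following properties.*

*If ${\cal M}$ halts, then $f$ has a stable model, $(\deg f^n)$ satisfies a linear recurrence, $\delta(f)$ is an algebraic integer, and $\delta(g)<\delta(f)$.*

*If ${\cal M}$ does not halt, then $\delta(f)=\delta(g)$, and this number is transcendental.*

*Consequently, each of the following questions is undecidable for plane maps over ${\bf Q}$:*

1. *Are $\delta(f)$ and $\delta(g)$ equal?*
2. *Is $\delta(f)$ algebraic?*
3. *Does $(\deg f^n)$ satisfy a linear recurrence with constant coefficients?*
4. *Does $f$ have a stable model?*

Dimension two is the lowest possible, since $\delta(f)=\deg f$ on a curve.

The maps are built from circle homeomorphisms. Let ${\rm PL}$ be the group of increasing, piecewise linear homeomorphisms $F$ of ${\bf R}$ which commute with $x\mapsto x+1$ and have rational breakpoints and coefficients. We write $\rho(F)=\lim F^n(0)/n$, and we call $F$ *periodic* if it has finite order on ${\bf R}/{\bf Z}$.

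**Theorem 2.** *From $F\in{\rm PL}$ one can compute rational maps $f,g$ of ${\bf P}^2$, defined over ${\bf Q}$, such that:*

*(i) If $F$ is periodic, then $f$ has a stable model, $(\deg f^n)$ satisfies a linear recurrence, $\delta(f)$ is an algebraic integer, and $\delta(g)<\delta(f)$.*

*(ii) If $\rho(F)$ is irrational, then $\delta(g)=\delta(f)$.*

*(iii) If $\rho(F)$ is irrational with unbounded partial quotients, then $\delta(f)$ is transcendental.*

For birational surface maps (Diller and Favre [DF]) and for polynomial maps of ${\bf C}^2$ (Favre and Jonsson [FJ]), the degrees always satisfy a linear recurrence. Favre [F] found monomial maps which cannot be stabilized, and Birkett [B] found such a skew product. Bell, Diller and Jonsson [BDJ] gave the first transcendental dynamical degree. Their examples preserve a two-form up to a constant, and Diller and Lin [DL] had associated circle maps to maps of that kind. Our equation (1.2) has the same shape as the equation in [BDJ], and the use of periodic approximations in §2 also comes from there. We impose no invariant two-form, and this allows every element of ${\rm PL}$ to occur.

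Xie [X] gave an algorithm which approximates dynamical degrees to any precision, and remarked that an exact algorithm should not be expected. Theorem 1 confirms this already on the plane.

The paper is arranged as follows. In §1 we construct $f$ and compute $\delta(f)$. In §2 we prove transcendence, and in §3 we construct $g$. The next two sections supply the circle maps to which Theorem 2 is applied: §4 computes rotation numbers by a vector Euclidean algorithm, and §5 makes this algorithm follow a counter machine. Theorem 1 is deduced in §6.

## §1. Plane Maps from Circle Maps

Let $N={\bf Z}^3/{\bf Z}(1,1,1)$, with generators $e_0,e_1,e_2$, and let $M=\{m\in{\bf Z}^3:\sum m_i=0\}$ be the dual lattice. The monomials $x^m$, $m\in M$, are the characters of the torus ${\bf T}=\{x_0x_1x_2\ne0\}\subset{\bf P}^2$. A vector $v\in N_{\bf R}$ defines the monomial valuation

$$\nu_v\Big(\sum c_mx^m\Big)=\min\{\langle m,v\rangle:c_m\ne0\}.$$

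In particular, $\nu_{e_l}$ is the order of vanishing along $\{x_l=0\}$. Put $\|v\|=\sum_i(v_i-\min_jv_j)$, and let $\sigma$ be the automorphism $e_l\mapsto e_{l+1}$ of $N$.

The set $\{\|v\|=1\}$ is the boundary of the triangle with vertices $e_l$. We parametrize it by $\gamma:{\bf R}/3{\bf Z}\to N_{\bf R}$, where $\gamma(l)=e_l$ and $\gamma$ is affine between integers. Given $F\in{\rm PL}$, let ${\cal B}\subset{\bf R}$ consist of ${\bf Z}$, $F^{-1}({\bf Z})$ and the breakpoints of $F$. The rays through $\gamma({\cal B})$ define a $\sigma$-invariant rational fan $\Sigma$. By a *cone* we mean a closed two-dimensional cone of $\Sigma$. Set

$$T(s\gamma(x))=\lambda s\,\gamma(F(x)),\qquad s\ge0.\tag{1.1}$$

Then $T$ commutes with $\sigma$, and on each cone $\tau$ it agrees with an invertible rational linear map $T_\tau$. Let $(t_0(v),t_1(v),t_2(v))$ be the representative of $Tv$ with sum zero. We choose the integer $\lambda\ge1$ so that the linear pieces of the $t_i$ belong to $M$.

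A continuous function $\varphi$, equal to a linear form $\varphi_\tau$ on each cone $\tau$, is *strictly convex* if $\varphi_\tau(v)<\varphi(v)$ whenever $v\notin\tau$. Every complete rational fan in the plane carries such a function with pieces in $M$. Summing over the powers of $\sigma$, we fix one which is $\sigma$-invariant. It is positive away from $0$, because $v+\sigma v+\sigma^2v=0$. For a large integer $\kappa$ we put

$$h_i=t_i-\kappa\varphi,\qquad \psi=-(h_0+h_1+h_2)=3\kappa\varphi.$$

Then $-h_i$ is strictly convex. Hence $h_i(v)=\min_{m\in\Pi_i}\langle m,v\rangle$ for a lattice polygon $\Pi_i$, which has one vertex $m_{i,\tau}$ for each cone and one edge for each ray. In §§1–3 we impose finitely many conditions on $\kappa$. Each can be checked, and each holds for all large $\kappa$.

Since $\psi(T^jv)$ is comparable to $\lambda^j\|v\|$, there is a unique $\delta>\lambda$ with

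$$\sum_{j\ge0}\psi(T^je_0)\,\delta^{-j-1}=1.\tag{1.2}$$

The function $\Phi(v)=\sum_{j\ge0}\psi(T^jv)\delta^{-j-1}$ is positively homogeneous, $\sigma$-invariant and comparable to $\|v\|$. It satisfies

$$\psi+\Phi\circ T=\delta\,\Phi,\qquad \Phi(e_0)=\Phi(e_1)=\Phi(e_2)=1.\tag{1.3}$$

We will consider maps $f=[P_0:P_1:P_2]$, where $P_i$ is a Laurent polynomial with Newton polygon $\Pi_i$.

**Lemma 1.1.** *Such a map is dominant, and $\nu_v(G\circ f)=\nu_{Tv}(G)$ for every $v$ and every nonzero rational function $G$.*

*Proof.* We have $\nu_v(x^m\circ f)=\sum m_ih_i(v)=\langle m,Tv\rangle$. If $v$ has irrational direction, then so does $Tv$, and these numbers are distinct for distinct $m$. This gives the formula for Laurent polynomials $G\neq0$, and in particular $G\circ f\ne0$. Both sides are continuous in $v$, so the formula holds for all $v$. ∎

Let $C\subset{\bf P}^2$ be an irreducible curve. We define $v_n=v_n(C)\in N$ and integers $r_i$ by

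$$\langle m,v_n\rangle={\rm ord}_C(x^m\circ f^n),\qquad r_i={\rm ord}_C(P_i\circ f^n)-h_i(v_n).$$

Thus $v_{n+1}=Tv_n+\sum r_ie_i$. The *defect* of $C$ at time $n$ is

$$\epsilon_n(C)=\Phi(Tv_n)+r_0+r_1+r_2-\Phi(v_{n+1}).$$

Finally, put $E_n=\sum_C\deg C\cdot\Phi(v_n(C))$. This is a finite sum.

**Lemma 1.2.** *The ratio $E_n/\deg f^n$ lies between positive constants, and*

$$E_{n+1}=\delta E_n-\sum_C\deg C\cdot\epsilon_n(C).\tag{1.4}$$

*Proof.* Write $f^n$ as three forms without common factor. Then $\|v_n(C)\|$ is the order of their product along $C$, so $\sum\deg C\cdot\|v_n(C)\|=3\deg f^n$. This proves the first claim.

The divisor of $P_i\circ f^n$ has degree zero. Hence $\sum_C\deg C\,(r_0+r_1+r_2)=\sum_C\deg C\cdot\psi(v_n)$, and (1.4) follows from (1.3). ∎

We call an irreducible curve meeting ${\bf T}$ *degenerate* if the restrictions of $P_0,P_1,P_2$ to it span a space of dimension at most one. A nondegenerate curve is not contracted, and at most one $P_i$ vanishes on it. Let $\Delta$ be the Newton triangle of $(x_0+x_1+x_2)/x_0$.

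**Lemma 1.3.** *Let $H\ne0$ be a Laurent polynomial, and let ${\cal A}$ be a finite-dimensional affine space of triples $(P_0,P_1,P_2)$. Suppose that for each $i$ there is a lattice translate of $2\Delta$ such that ${\cal A}$ is preserved by adding $HQ$ to $P_i$, for every $Q$ supported on that translate. Then for a general member of ${\cal A}$, every degenerate curve lies in $\{H=0\}$.*

*Proof.* Take distinct points $y_1,y_2,y_3\in{\bf T}-\{H=0\}$. Quadratic polynomials take arbitrary values at three points. Hence the affine map sending a member of ${\cal A}$ to the $3\times3$ matrix $(P_i(y_j))$ is onto.

Matrices of rank at most one have codimension 4, and the triples $(y_j)$ have dimension 6. So for a general member of ${\cal A}$, the triples giving rank at most one form a set of dimension at most 2. A degenerate curve outside $\{H=0\}$ would give a set of dimension 3. ∎

The dimension condition can be tested by elimination. If the data are defined over ${\bf Q}$, a rational member satisfying it can therefore be found by search.

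We take $H=1$ and let ${\cal A}$ consist of the triples supported on the $\Pi_i$ with vertex coefficients 1. Lemma 1.3 applies for large $\kappa$. From now on, $f$ denotes the resulting map over ${\bf Q}$, which has no degenerate curves.

**Theorem 1.4.** *We have $\delta(f)=\delta$. If $F$ is periodic, then $f$ has a stable model, $(\deg f^n)$ satisfies a linear recurrence, and $\delta$ is an algebraic integer.*

*Proof.* We follow a curve $C$. As long as $f^n(C)$ meets ${\bf T}$, it is a curve. Then $v_n=0$, the $r_i$ are nonnegative, and at most one of them is nonzero. So $\epsilon_n(C)=0$ by (1.3).

The first image which misses ${\bf T}$ is still a curve, so it is a coordinate line. By Lemma 1.1, the valuation $G\mapsto{\rm ord}_C(G\circ f^n)$ is monomial from then on. Hence all $r_i$ vanish, and again $\epsilon_n(C)=0$. Thus $E_n=\delta^nE_0$, and $\delta(f)=\delta$.

If $F$ is periodic, then $T^Q=\lambda^Q{\rm id}$ for some $Q\ge1$, and (1.2) becomes the monic equation

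$$\delta^Q-\lambda^Q=\sum_{j<Q}\psi(T^je_0)\,\delta^{Q-1-j}.$$

Let $X$ be the toric surface whose rays are the finitely many rays through the $T^je_l$. It is projective and ${\bf Q}$-factorial, and it dominates ${\bf P}^2$. By Lemma 1.1, $f$ maps each boundary curve of $X$ onto a boundary curve. So $f$ contracts no curve of $X$, and $(f^n)^*=(f^*)^n$ on divisors. If $L$ is the pullback of a line, then $\deg f^n=(f^*)^nL\cdot L$ satisfies a linear recurrence. ∎

## §2. Transcendental Degree Growth

Put $z=1/\delta$ and fix a Euclidean norm on $N_{\bf R}$. By (1.2) we have $z\psi(e_0)<1$. So for large $\kappa$ we have $z|T_\tau|\le1/2$ for all $\tau$. To an arbitrary sequence of cones $w=(w_0,w_1,\dots)$ we associate the linear form

$$\Lambda_w=\sum_{j\ge0}z^{j+1}\,\psi_{w_j}\circ T_{w_{j-1}}\circ\cdots\circ T_{w_0}.$$

Its norm is at most $C_1=2\max|\varphi_\tau|/\varphi(e_0)$, which does not depend on $\kappa$. We take $\kappa$ so large that $\psi+\Lambda\circ T$ is strictly convex for every linear form $\Lambda$ of norm at most $C_1$.

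We call $w$ an *itinerary* of $v$ if $T^jv\in w_j$ for all $j$.

**Lemma 2.1.** *$\Lambda_w(v)\le\Phi(v)$, with equality if and only if $w$ is an itinerary of $v$.*

*Proof.* Let $w^+=(w_1,w_2,\dots)$. By strict convexity,

$$\Lambda_w(v)=z\big(\psi_{w_0}(v)+\Lambda_{w^+}(T_{w_0}v)\big)\le z\big(\psi(v)+\Lambda_{w^+}(Tv)\big),$$

with equality exactly when $v\in w_0$. Now iterate. The remainder after $n$ steps is $O(2^{-n})$. ∎

Suppose that $\rho=\rho(F)$ is irrational. By Poincaré's theorem there is a continuous nondecreasing function $h$, commuting with $x\mapsto x+1$, such that $h\circ F=h+\rho$.

No itinerary of $e_0$ is eventually periodic. Indeed, a cone corresponds to an interval of length at most 1, and its image under $h$ also has length at most 1. This image cannot contain an orbit of an irrational rotation of ${\bf R}/3{\bf Z}$.

**Lemma 2.2.** *Suppose that $\rho$ has unbounded partial quotients, and let $w$ be an itinerary of $e_0$. For every integer $K\ge2$ there are integers $t\ge Q\ge1$ such that $w_{j+Q}=w_j$ for $t\le j<Kt$.*

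*Proof.* Let $b$ be the number of points of ${\cal B}$ modulo 1. Choose consecutive convergents $p/q$ and $p'/q'$ of $\rho$ with $q'>3qK^{4b+1}$. Put $Q=3q$ and $\eta=|q\rho-p|$.

If $w_j\ne w_{j+Q}$, then the closed interval between $F^j(0)$ and $F^{j+Q}(0)-3p$ meets ${\cal B}$. So the closed interval between $h(0)+j\rho$ and $h(0)+j\rho+3(q\rho-p)$ meets $h({\cal B})$. The points $j\rho$, $0\le j<q'$, are $\eta$-separated modulo 1. Hence this happens for at most $4b$ indices $j<q'$.

Therefore one of the intervals $[K^sQ,K^{s+1}Q)$, $0\le s\le4b$, contains no such index. We take $t=K^sQ$. ∎

**Theorem 2.3.** *If $\rho(F)$ is irrational with unbounded partial quotients, then $\delta$ is transcendental.*

*Proof.* Given $K$, take $t$ and $Q$ from Lemma 2.2. Let $w'$ agree with $w$ for $j<t+Q$ and have period $Q$ from $t$ on. Then $w'$ agrees with $w$ for $j<Kt$, and it is not an itinerary of $e_0$. Since $\Lambda_w(e_0)=1$, Lemma 2.1 gives

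$$0<1-\Lambda_{w'}(e_0)\le2C_1|e_0|\,2^{-Kt}.\tag{2.1}$$

Let $A$ be the product of the $T_{w'_j}$ over one period. Since $|z^QA|\le1/2$, we have $0<|\det(I-z^QA)|<4$. Summing the geometric series gives

$$(1-\Lambda_{w'}(e_0))\det(I-z^QA)=G(z).$$

Here $G$ is an integer polynomial of degree at most $3t$, with coefficients bounded by $C_2^t$, and $C_2$ is independent of $K$ and $t$.

Suppose that $z$ is algebraic. Since $G(z)\ne0$, clearing denominators and taking the norm gives $|G(z)|\ge C_3^{-t}$, with $C_3$ independent of $K$ and $t$. This contradicts (2.1) for large $K$. ∎

## §3. One More Exceptional Curve

We now construct $g=[P_0:P_1:P_2]$, with the same Newton polygons as $f$. It contracts a line, and this line has a defect exactly when the ray through $e_0$ is periodic under $T$.

Let $H=(x_0+x_1+x_2)/x_0$ and $\Gamma=\{H=0\}$. Let $\ell_*$ be the ray of $\Sigma$ through $T^{-1}e_0$. For each ray $\ell$ of $\Sigma$, choose an adjacent cone $\tau(\ell)$ and a primitive $m(\ell)\in M$ orthogonal to $\ell$. Put $u_\ell=1-x^{m(\ell)}$, and let $P_{i,\ell}$ be the part of $P_i$ on the edge of $\Pi_i$ corresponding to $\ell$. We require that the vertex coefficients be 1, and that

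$$(P_0,P_1,P_2)\equiv(H^3,\,1+H,\,1)\pmod{H^4},\tag{3.1}$$

$$P_{i,\ell}\equiv\begin{cases}x^{m_{i,\tau(\ell)}}&\text{if }\ell\ne\ell_*\\ u_\ell\,x^{m_{i,\tau(\ell)}}&\text{if }\ell=\ell_*\end{cases}\pmod{u_\ell^3}.\tag{3.2}$$

These conditions can be met. For large $\kappa$, the triangle $3\Delta$ is interior to $\Pi_i$, and $\Pi_i=\Pi_i'+4\Delta$ for a lattice polygon $\Pi'_i$ with normal fan $\Sigma$. Moreover the edges of $\Pi_i'$ have lattice length at least 4, and its interior contains a lattice translate of $2\Delta$.

We add $H^4P_i'$ to the right side of (3.1), where $P'_i$ is supported on $\Pi_i'$ and has vertex coefficients 1. The initial form of $H$ along $\ell$ is a monomial, or a monomial times $1+x^{m(\ell)}$, so it is invertible modulo $u_\ell^3$. Thus (3.2) can be arranged using three consecutive interior points of each edge of $\Pi_i'$.

The coefficients interior to $\Pi_i'$ remain free. By Lemma 1.3 we obtain a map $g$ over ${\bf Q}$ whose only degenerate curve is $\Gamma$.

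To follow the orbit of $\Gamma$, we expand functions in powers of $t=H$, with coefficients in the field ${\bf K}={\bf C}(\Gamma)$.

**Lemma 3.1.** *Let $j\ge0$ and $v=3T^je_0$. There is $\xi\in N\otimes{\bf K}$, not proportional to $v$, such that*

$$x^m\circ g^{j+1}=t^{\langle m,v\rangle}\big(1+\langle m,\xi\rangle t+O(t^2)\big)\quad\text{for all }m\in M.\tag{3.3}$$

*The order of $P_i\circ g^{j+1}$ is $h_i(v)$ if $v\notin\ell_*$, and $h_i(v)+1$ if $v\in\ell_*$.*

*Proof.* For $j=0$, (3.3) follows from (3.1). Assume it for $j$, and substitute it into $P_i$. Since $v\in3N$, the monomials of $P_i$ which are not of lowest order have order at least $h_i(v)+3$.

If $v$ is interior to a cone $\tau$, we get $P_i=x^{m_{i,\tau}}(1+O(t^3))$. If $v$ lies on a ray $\ell$, then $\langle m(\ell),\xi\rangle\ne0$, so $u_\ell$ has order exactly 1. By (3.2), the same formula holds with $\tau=\tau(\ell)$ when $\ell\ne\ell_*$. When $\ell=\ell_*$ we get $P_i=u_\ell\,x^{m_{i,\tau}}(1+O(t^2))$.

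This gives the orders. In every case (3.3) holds for $j+1$ with the pair $(T_\tau v,T_\tau\xi)$, and $T_\tau$ is invertible. ∎

**Theorem 3.2.** *If $\rho(F)$ is irrational, then $\delta(g)=\delta$. If $F$ is periodic, then $\delta(g)<\delta$.*

*Proof.* We apply Lemma 1.2 to $g$. A curve which is never mapped onto $\Gamma$ has no defect, as in Theorem 1.4.

Suppose that $g^k(C)=\Gamma$, and let $e={\rm ord}_C(H\circ g^k)$. Up to time $k$ the defect is zero as before; at time $k$ we have $(r_0,r_1,r_2)=(3e,0,0)$. By Lemma 3.1, the defect at time $k+1+j$ is $3e$ if $T^je_0\in\ell_*$, and zero otherwise.

If $\rho(F)$ is irrational, then $T^je_0$ never lies on $\ell_*$. So $E_n=\delta^nE_0$, and $\delta(g)=\delta$.

If $F$ is periodic, fix $j$ with $T^je_0\in\ell_*$. By Lemmas 1.1 and 3.1, a curve contracted by $g^k$ goes to a point whose homogeneous coordinates are all 0 or 1. No such point lies on $\Gamma$. So every component of $g^{k*}\Gamma$ is mapped onto $\Gamma$, and $\sum_C e\deg C=\deg g^k$.

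All defects are nonnegative, so $E_{n+1}\le\delta E_n$ for every $n$. With $n=k+1+j$, we obtain

$$E_{n+1}\le\delta E_n-3\deg g^k\le\delta E_n-cE_k\le(\delta-c\,\delta^{-1-j})E_n$$

for a constant $c>0$. Thus $\delta(g)<\delta$. ∎

Theorems 1.4, 2.3 and 3.2 together prove Theorem 2.

## §4. Rotation Numbers and a Euclidean Algorithm

The notation of this section and the next is independent of §§1–3. We write $|x|$ for the sum of the coordinates of a vector, and $x\circ y$ for the coordinatewise product.

The algorithm below is a weighted form of the twisting along two families of curves in Penner's construction [P], applied to affine laminations [HO] on a torus. Belk, Hyde and Moore [BHM] used renormalization to exhibit an element of ${\rm PL}$ with quadratic irrational rotation number. We need no results from these papers.

Let $W$ be an $m\times m$ matrix with positive entries, and put $W^\sharp_{ji}=1/W_{ij}$. Let $u\ge0$ and $v>0$ be vectors in ${\bf R}^m$. We extend all indices periodically to ${\bf Z}$, and tile ${\bf R}$ by consecutive intervals $I_j$ of length $v_j$, with $I_1$ starting at 0. Let $\omega_i$ be a piecewise linear homeomorphism with slope $W_{ij}$ on $I_j$. Set

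$$F_i(x)=\omega_i^{-1}(\omega_i(x)+u_i),\qquad F_W(u,v)=F_m\circ\cdots\circ F_1.$$

These maps commute with translation by $|v|$, and we rescale so that this period is 1. For rational data, $F_W(u,v)\in{\rm PL}$. We denote its rotation number by $\rho_W(u,v)$.

**Lemma 4.1.** *(i) If $d$ is a vector of nonnegative integers, then $F_W(u+d\circ Wv,v)=F_W(u,v)+|d|$.*

*(ii) If $u,v>0$, then $\rho_W(u,v)\,\rho_{W^\sharp}(v,u)=1$, and $F_W(u,v)$ is periodic if and only if $F_{W^\sharp}(v,u)$ is.*

*Proof.* Part (i) follows from $\omega_i(x+|v|)=\omega_i(x)+(Wv)_i$.

For (ii), consider a particle moving in the grid ${\bf Z}^2$. It enters the node $(i,j)$ either from the left, with a position $a\in(0,u_i)$, or from below, with a position $b\in(0,v_j)$. With $w=W_{ij}$, put $s=a$ in the first case and $s=u_i+wb$ in the second.

- If $s<wv_j$, it goes up to $(i+1,j)$, with position $s/w$.
- If $s>wv_j$, it goes right to $(i,j+1)$, with position $s-wv_j$.

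We discard the countably many trajectories on which equality occurs.

Identify $b$ with a point of $I_j$. Then the passage across row $i$ is the map $F_i$. So $\rho_W(u,v)$ is the limiting ratio of steps to the right to steps up.

Now exchange rows and columns, and replace $a$, $b$, $s$ by $u_i-a$, $v_j-b$, $(u_i+wv_j-s)/w$. This turns the rule into the one for $(W^\sharp,v,u)$. Hence the two rotation numbers are reciprocal.

Finally, a circle homeomorphism with dense periodic points has finite order. So either map is periodic exactly when all the remaining trajectories are periodic modulo $(m{\bf Z})^2$. ∎

We call a positive rational square matrix $\Omega$ *$k$-split* if for each $(i,j)$ there are positive rationals $w^{ij}_a$, $a\in{\bf Z}/k$, with

$$\sum_aw^{ij}_a=\Omega_{ij},\qquad\sum_a1/w^{ij}_a=\Omega_{ji}.$$

**Proposition 4.2.** *From a $k$-split matrix $\Omega$ and positive rational vectors $x_0,x_1$, one can compute $F\in{\rm PL}$ with the following property. Suppose that*

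$$x_n-x_{n+2}=d_n\circ\Omega x_{n+1},\tag{4.1}$$

*where the $d_n$ are nonzero vectors of nonnegative integers. If (4.1) holds for all $n$, with all $x_n>0$, then $\rho(F)$ has the continued fraction $[k|d_0|;k|d_1|,k|d_2|,\dots]$. If the $x_n$ are positive until one of them is the zero vector, then $F$ is periodic.*

*Proof.* Put $W_{(i,a),(j,b)}=w^{ij}_{a+b}$, and let $\hat x$ be the vector whose $(i,a)$ coordinate is the $i$-th coordinate of $x$. Then $W\hat x=W^\sharp\hat x=\widehat{\Omega x}$.

Let $F^{(n)}$ be the map of the pair $(\hat x_n,\hat x_{n+1})$, formed with $W$ for even $n$ and with $W^\sharp$ for odd $n$. We take $F=F^{(0)}$. If $x_{n+2}>0$, Lemma 4.1 gives

$$\rho(F^{(n)})=k|d_n|+1/\rho(F^{(n+1)}),$$

and $F^{(n)}$ is periodic if $F^{(n+1)}$ is. If $x_{n+2}=0$, then $F^{(n)}$ is an integer translation. ∎

**Lemma 4.3.** *Let the entries of $\Omega(R)$ belong to ${\bf Q}(R)$, and suppose that they are all asymptotic to the same $cR^2$, with $c>0$. Then for each large integer $R$, the matrix $\Omega(R)$ is $k$-split for some $k$.*

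*Proof.* We first prove the following claim, for an integer $S\ge2$. If $x$ is rational with denominator $d\le2S^j$, then there is a finite list of positive rationals $w$ with

$$\sum w\equiv x,\qquad\sum1/w\equiv0\pmod{\bf Z},\qquad\sum(w+1/w)\le C_jS^2,$$

where $C_j$ depends only on $j$.

For $j=0$, use the empty list or $w=1/2$. For the inductive step we may assume $d>2b$, where $b=S^{j-1}$. Write $x\equiv a/d$ with $d\le a<2d$, and write $a=nb+b'$ with $b\le b'<2b$. Then $n\le4S$. Take $n$ copies of $b/d$ and one copy of $b'/d$. Their sum is $a/d$, and the sum of their reciprocals is $nd/b+d/b'\le10S^2$. The last two fractions have denominators at most $2S^{j-1}$. We apply the inductive hypothesis to their negatives and append the reciprocals of the two resulting lists. This proves the claim.

The entries of $\Omega(R)$ have denominators bounded by a power of $R$. We use the claim with $S=\lceil\sqrt R\,\rceil$, and put $k=\lfloor0.9\,cR^2\rfloor$. For a pair of entries $\Omega_{ij},\Omega_{ji}$, take the list for $\Omega_{ij}$ and the reciprocals of the list for $\Omega_{ji}$. This uses $O(R)$ numbers.

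It remains to find $k'=k-O(R)$ numbers with sum $A$ and sum of reciprocals $B$, where $A$ and $B$ are integers asymptotic to $cR^2$. Three copies of $w=3$ change $A-B$ by 8, so we may assume that $3\mid A-B$. Now take $n_1$ copies of $1$, $2n_2$ copies of $2$, and $2n_3$ copies of $1/2$, where

$$n_2+n_3=A+B-2k',\qquad n_2-n_3=(A-B)/3,\qquad n_1=k'-2n_2-2n_3.$$

The first two right sides have the same parity, so the $n_i$ are integers. They are asymptotic to $0.5\,cR^2$, $0.1\,cR^2$ and $0.1\,cR^2$, so they are positive. ∎

## §5. Counter Machines

A counter machine has counters $n_1,\dots,n_c$, initially zero, and a finite program. At each step, according to the current line and to which counters vanish, it either halts, or changes one counter by $\pm1$ and moves to another line. The counters stay nonnegative. It is undecidable whether a counter machine halts [M].

**Proposition 5.1.** *From a counter machine ${\cal M}$ one can compute $F\in{\rm PL}$ such that $F$ is periodic if ${\cal M}$ halts, and $\rho(F)$ is irrational with unbounded partial quotients otherwise.*

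The proof occupies this section. We may assume that $c\ge2$. We may also assume that certain lines are *marked*, and that an infinite run visits marked lines infinitely often, with unbounded gaps. To arrange this, use two extra counters to insert a delay loop of growing length after each step, followed by one marked step.

### A schedule

We use tokens ${\sf H},{\sf J},{\sf C}_0,\dots,{\sf C}_c$, each carrying an even integer, its time. The earliest token *rings* and is then given a later time. Put $\Delta=6(c+1)$ and $\ell_*=4\Delta+6$.

One step of ${\cal M}$ corresponds to one *round*. At the start of a round, ${\sf H}$, ${\sf J}$ and ${\sf C}_k$ have times $t$, $t+a$ and $t+\tau_k$. There is also an even integer $L$, the delay, and

$$a\ge\Delta,\qquad a+\ell_*\le\tau_k\le L-6,\qquad\tau_k-\tau_0=\Delta n_k-6k\quad(k\ge1).\tag{5.1}$$

The middle condition includes $k=0$. The $\tau_k$ differ by nonzero multiples of 6, and ${\sf C}_k$ precedes ${\sf C}_0$ exactly when $n_k=0$. We start from any solution of (5.1) with $t=0$ and all $n_k=0$.

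Put $a^*=0$ if the current line is marked, and $a^*=a$ otherwise. A round has three parts.

1. ${\sf H}$ rings and is reset to $t+L$.
2. ${\sf J}$ rings and is reset to $t+a^*+L$. If ${\cal M}$ halts at this step, we stop. Otherwise we postpone ${\sf H}$ by $\Delta$ and ${\sf J}$ by $2\Delta$. To increase $n_k$, we postpone ${\sf C}_k$ by $\Delta$. To decrease $n_k$, we postpone every ${\sf C}_j$, $j\neq k$, by $\Delta$. The new delay $L'$ is the difference between the new and old times of ${\sf J}$.
3. The ${\sf C}_k$ ring in turn, and each is reset to a time $L'$ later.

If $\Delta_k\in\{0,\Delta\}$ is the postponement of ${\sf C}_k$, then the next round has

$$t'=t+L+\Delta,\qquad a'=a^*+\Delta,$$
$$\tau_k'=\tau_k+\Delta_k+\Delta+a^*-a,\qquad L'=L+2\Delta+a^*-a.$$

So (5.1) persists. In an infinite run, the values of $a$ at marked rounds are unbounded.

We assign the *length* $\ell=\ell_*$ to a ring of ${\sf J}$, and $\ell=6$ to every other ring. By (5.1), just after a token has rung and been reset, all token times exceed the time of that ring by at least $\ell$.

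The order of the rings in part 3 reveals which counters vanish. Hence the schedule is run by a finite automaton. In state $q$, a ring of token $i$ triggers the *instruction* $(q,i)$, which either halts or specifies the postponements and a new state $q'$. Pairs $(q,i)$ which do not fit the pattern of a round are declared to be halting.

### Linear form of the schedule

Let $R$ be a large integer, and put

$$\theta=R^{-2},\qquad\beta=\theta^{-1}-\theta.$$

We record the times in the vector $X$ with $X_k=\theta^{\,{\rm time\ of\ }k}$. At the even time $s$, the *clock* is $V=\theta^s(1-\theta^L)$. When token $i$ rings, we put

$$U=X_i=\theta^s,\qquad Y_i=X_i-V,\qquad Y_k=X_k\quad(k\ne i).$$

Then $Y_i=\theta^{s+L}$, so subtracting the clock resets the token.

There is one exception. When ${\sf J}$ rings in a marked round, the clock will be $V=X_{\sf J}$, so that $Y_{\sf J}=0$. We then reset ${\sf J}$ by adding $Y_{\sf H}$ to $Y_{\sf J}$.

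In all cases the new vector is $X'=DAY$. Here $A$ is the identity or this elementary matrix, and $D$ is diagonal with entries among $1,\theta^\Delta,\theta^{2\Delta}$. Unless ${\sf J}$ rings, $D=I$. We also put

$$S_0=\theta^\ell(U-X'_i),\qquad S_1=\theta S_0,\qquad\mu=1,\tag{5.2}$$

so that $S_0$ is the clock at time $s+\ell$. For the ring of ${\sf H}$ in a marked round, we use instead

$$S_0=2(1-\theta^2)\theta^6U+\theta^2X'_{\sf J},\qquad S_1=2\theta^7U-\theta X'_{\sf J},\qquad\mu=1/2.\tag{5.3}$$

For each non-halting instruction, $U,X,X',S_0,S_1$ are linear functions of the independent variables $(V,Y)$.

### The vectors

Our vectors are functions on $I=\{0\}\cup\{\pm1\}^K\subset{\bf R}^K$, with $K$ large and independent of $R$. Let $o$ be the indicator function of $0$, and ${\bf 1}$ the constant function. Each of the following objects is given its own coordinate function $\chi$ of ${\bf R}^K$.

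- For each instruction and each $0\le n<\ell$, the vector $p_n=(2+\chi)/(2\,\#I)$. It is positive, and $|p_n|=1$.
- For each state $q$ and token $k$, the column $\gamma_{q,k}=\chi$ of a matrix $\Gamma_q$.
- For each instruction, each $4\le n\le\ell-2$ and each token, one column $\chi$ of a matrix $G_n$.

Using the vectors $p_n$ of the instruction $(q,i)$, we define the $i$-th columns of matrices $Z_q$ and $Z_q'$ to be

$$(1-\theta^2)p_0+\theta^2p_2-o\qquad\text{and}\qquad(1-\theta^2)p_1+\theta^2p_3-o.$$

We seek a matrix $\hat\Omega$ which satisfies, for all states and instructions,

$$\hat\Omega o=\hat\Omega p_2=\beta{\bf 1},\qquad\hat\Omega Z_q=\Gamma_q,\qquad\hat\Omega Z'_q=0.\tag{5.4}$$

Consider a non-halting instruction $(q,i)$. Choose diagonal matrices $D_4=I,D_5,\dots,D_{\ell-2}=D$ such that the diagonal entries of $D_{n+1}D_n^{-1}$ are $1$ or $\theta^{1/2}$. This is possible since $\ell_*-6=4\Delta$. The *chain* of the instruction consists of the following linear functions of $(V,Y)$:

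$$\begin{aligned}
x_0&=Vo+Z_qX,\\
x_1&=\theta Vo+\theta Z_q'X,\\
x_2&=\theta^2Vp_2+Z_qY,\\
x_3&=\theta^3Vp_3+\theta Z'_qY-p_1\circ\Gamma_qY,\\
x_n&=\theta^nVp_n+G_nD_nAY\qquad(4\le n\le\ell-2),\\
x_{\ell-1}&=x_{\ell+1}+\mu\,p_{\ell-1}\circ(\beta S_0{\bf 1}+\Gamma_{q'}X'),\\
x_\ell&=S_0o+Z_{q'}X',\\
x_{\ell+1}&=S_1o+\theta Z'_{q'}X'.
\end{aligned}$$

The chain of a halting instruction consists of the same $x_0,\dots,x_3$, followed by $x_4=0$.

**Lemma 5.2.** *There is a matrix $\hat\Omega$ with entries in ${\bf Q}(R)$ such that (5.4) holds, every entry of $\theta\hat\Omega$ tends to 1 as $R\to\infty$, and every chain satisfies*

$$x_n-x_{n+2}=p_n\circ\hat\Omega x_{n+1}\tag{5.5}$$

*identically in $(V,Y)$. Here $p_{\ell-1}$ is to be replaced by $\mu p_{\ell-1}$.*

*Proof.* From the definitions,

$$x_0-x_2=(1-\theta^2)Vp_0,\qquad x_1-x_3=p_1\circ\big(\theta(1-\theta^2)V{\bf 1}+\Gamma_qY\big).$$

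So (5.4) implies (5.5) for $n=0,1$. It also implies (5.5) for $n=\ell-1$. The remaining equations prescribe

$$\hat\Omega x_n=(x_{n-1}-x_{n+1})/p_{n-1},\qquad3\le n\le\ell-1,\tag{5.6}$$

with coordinatewise division. For a halting instruction only $n=3$ occurs.

Put $V_n=\theta^nV$. Put $Y^{(n)}=Y$ for $n\le3$, $Y^{(n)}=D_nAY$ for $4\le n\le\ell-2$, and $Y^{(\ell-1)}=X'$. For $3\le n\le\ell-1$ we express $x_n$ in the variables $(V_n,Y^{(n)})$. As $R\to\infty$, the coefficient of $V_n$ tends to $p_n$. The coefficients of $Y^{(n)}$ tend to

$$-p_1\circ\gamma_{q,k}\ \ (n=3),\qquad\text{the columns of }G_n,\qquad\mu\,p_{\ell-1}\circ\gamma_{q',k}\ \ (n=\ell-1).\tag{5.7}$$

For $n=\ell-1$ this uses (5.2), (5.3), $U=V+Y_i$ and $\theta^{\ell-1}D^{-1}\to0$. These show that the coefficients of $\mu\beta S_0-V_{\ell-1}$ and of $x_{\ell+1}$ tend to 0.

Thus (5.4) and (5.6) prescribe $\hat\Omega$ on a finite list of vectors $b(R)$. Their limits $b(\infty)$ are $o$ and, for each instruction, the vectors $p_0-o$, $p_1-o$, $p_n$ $(n\ge2)$ and (5.7).

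These limits are linearly independent. Indeed, on $\{\pm1\}^K$ each of them other than $o$ involves a monomial, $\chi$ or $\chi\chi'$, which occurs in no other. So $\hat\Omega$ exists for large $R$. We complete the list to a basis by fixed vectors $b$, and put $\hat\Omega b=\theta^{-1}|b|{\bf 1}$ for these.

It remains to see that $\theta\hat\Omega b(R)\to|b(\infty)|{\bf 1}$ for each basis vector. This is clear for the vectors in (5.4). For (5.6), we work in the variables $(V_n,Y^{(n)})$. The coefficients of $x_{n+1}$ are bounded, and those of $Y^{(n-1)}$ are $O(\theta^{-1/2})$. Hence $\theta(x_{n-1}-x_{n+1})$ tends to $V_np_{n-1}$, and $\theta\hat\Omega x_n$ tends to $V_n{\bf 1}$. This is the required limit, since $|p_n|=1$ and the vectors (5.7) have sum zero. ∎

*Proof of Proposition 5.1.* Put $B=4\,\#I$ and $\Omega=\hat\Omega/B$. By Lemma 4.3, $\Omega$ is $k$-split for large $R$. The vectors $Bp_n$ and $Bp_n/2$ are integral, so (5.5) has the form (4.1). We now join the chains along the schedule, beginning with the first ring of ${\sf H}$.

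Write $\langle S,S'\rangle$ for the pair of vectors $(So+Z_qX,\ S'o+\theta Z'_qX)$, where $q$ and $X$ are the current state and times. The columns of $\Gamma_q$ vanish at $0\in I$. So a step of (4.1) with $d=n\,o$ only subtracts $n\beta/B$ times one of the scalars $S,S'$ from the other.

In particular, two steps with $d=Bo$ take $\langle V,\theta V\rangle$ to $\langle\theta^2V,\theta^3V\rangle$. This advances the clock by 2. After a chain of type (5.2), we repeat these steps until the next token rings. We then have the pair $(x_0,x_1)$ of the next chain.

After a chain of type (5.3), put $P=X'_{\sf J}=\theta^aU$. Then

$$S_0-\beta S_1=P,\qquad S_1-\frac{n\beta}{B}P=\theta P,\qquad\text{where}\quad n=2B\,\frac{\theta^{6-a}-1}{\theta^{-2}-1}.\tag{5.8}$$

Since $a-6$ is positive and even, $n$ is a positive integer. So two steps, with $d=Bo$ and $d=n\,o$, lead to $\langle P,\theta P\rangle$. This is the start of the chain in which ${\sf J}$ rings with clock $V=X_{\sf J}$, as required.

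Next we check positivity. At a ring we have $0\le Y_k\le\theta^\ell U\le2\theta^\ell V$. Hence $x_n=\theta^nV(p_n+o(1))$ for $0\le n\le\ell-1$, or for $n\le3$ in a halting chain, uniformly as $R\to\infty$.

Between chains, the columns of $Z_q$ and $Z'_q$ are positive off $0$ and at least $-1$ at $0$. Unless a token is ringing, we have $X_k=O(\theta^2S)$ and $\theta X_k=O(\theta^2S')$. This also holds for the pair $\langle S_0,S_1\rangle$ of (5.3). So for large $R$ all our vectors are positive, except for the zero vector which ends a halting chain.

The requirements on $R$ are finite in number and effective, and they do not depend on the length of the run. We may therefore compute $R$, $\Omega$, $x_0$, $x_1$, and then the map $F$ of Proposition 4.2.

If ${\cal M}$ halts, the sequence reaches the zero vector, and $F$ is periodic. Otherwise the continued fraction of $\rho(F)$ is infinite. Its partial quotients include the numbers $kn$, with $n$ as in (5.8), and these are unbounded because $a$ is. ∎

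## §6. Consequences

*Proof of Theorem 1.* Apply Theorem 2 to the map $F$ of Proposition 5.1. This gives the two stated alternatives. If $\delta(f)$ is transcendental, then $f$ has no stable model and $(\deg f^n)$ satisfies no linear recurrence, since either would make $\delta(f)$ algebraic. So an answer to any of the four questions decides whether ${\cal M}$ halts. ∎

**Corollary 6.1.** *No computable function of $f$ bounds the order of the minimal recurrence for $(\deg f^n)$, among the plane maps over ${\bf Q}$ for which a recurrence exists.*

*Proof.* By Kronecker's criterion, a sequence with no recurrence has nonzero Hankel determinants of arbitrarily large size. Given a computable bound, we could run ${\cal M}$ and simultaneously search for a nonzero Hankel determinant whose size exceeds the bound. Exactly one of the two processes stops, and this would decide whether ${\cal M}$ halts. ∎

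**Corollary 6.2.** *If ZFC is consistent, there are explicit plane maps $f,g$ over ${\bf Q}$ such that $\delta(f)=\delta(g)$ and $\delta(f)$ is transcendental, but neither fact is provable in ZFC.*

*Proof.* Take for ${\cal M}$ a machine which searches for a contradiction in ZFC, and apply Gödel's second incompleteness theorem. ∎

The stable models in Theorem 1 are toric surfaces and may have quotient singularities. We do not claim that smooth ones exist.

Sections 1 and 2 use only that the ground field is infinite. Hence questions 2, 3 and 4 of Theorem 1 are also undecidable over $\overline{\bf F}_p$, for every prime $p$.
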